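\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Computing Posterior Expectations in Almost Linear Time for Elliptic Inverse Problems with Highly Informative Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a posterior expectation can be computed as cheaply as a prior expectation when the data are highly informative. The model is the finite difference discretisation, with $n$ coefficients, of Darcy flow through a log-normal medium of arbitrary variance whose correlation length is proportional to the mesh width. The pressure is observed at an arbitrary set of nodes, with noise that exceeds the mean pressure drop across one cell by an arbitrarily small power of $n$. The information in the data can then be almost linear in $n$. For data drawn from the model, we show that a posterior sample can be computed to any inverse polynomial accuracy in $O(n^{1+\varepsilon})$ operations, for every $\varepsilon>0$ and without an initial guess. Posterior expectations can therefore be estimated at the Monte Carlo cost of prior expectations, up to a factor $n^\varepsilon$. The result follows from a general theorem on conditioning Gaussian measures with $O(n^\varepsilon)$ Gauss--Newton solves.
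\end{abstract}

\section{Introduction}

Propagating a prior distribution through an elliptic partial differential equation (PDE) costs one PDE solve per sample. A basic question in uncertainty quantification is how much more one has to pay once the distribution is conditioned on data.

Scheichl, Stuart and Teckentrup \cite{sst} write the posterior expectation as a ratio of two prior expectations. They show that Monte Carlo estimators of this ratio, and under further assumptions quasi-Monte Carlo and multilevel estimators, converge at the same rates as for the prior. The constants depend on the data, however, and the relative second moment of the weights is at least exponential in the information gained. Their paper ends by asking what should be done when the noise is small or the observations are many.

Several partial answers are known. In fixed dimension, importance sampling from the Laplace approximation is robust to small noise \cite{ssw}. Likelihood-informed Markov chain methods \cite{clm} are designed for data that inform few directions. When the number of informed directions grows, the strongest guarantees that we know of for non-linear PDE models are those of Nickl and Wang \cite{nw} and, for Darcy flow with a computable initialisation, of Wang \cite{wang}. These concern smooth coefficients, and they bound the number of PDE solves by a polynomial in the size of the problem. In a different direction, it was recently shown that $n^{o(1)}$ gradient evaluations suffice to sample a strongly log-concave measure on $\R^n$ of condition number two \cite{openai}. That result does not apply to the posteriors considered here, for which no convexity is available and the Gauss--Newton Hessian is polynomially ill-conditioned.

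We prove that $n^{o(1)}$ PDE solves per posterior sample suffice in a non-linear problem in which almost all of the difficulties above are present. The medium is log-normal, with arbitrary variance, and extends over many correlation lengths. This is the multiscale setting of \cite{nps}, and it is typical of subsurface flow. There may be an observation at every node, and the information gain may exceed $n^{1-\varepsilon}$. Theorem~\ref{thm:darcy} shows that the total cost of a sample is nevertheless $O(n^{1+\varepsilon})$. The exponent one cannot be improved, since a sample has $n$ entries. To our knowledge, this is the first almost linear time guarantee for a non-linear PDE inverse problem in which the information gain is itself almost linear in the size of the problem.

The sampler has two parts. The first is a Markov chain on the manifold of parameter and noise pairs that reproduce the data. It preserves the posterior exactly, and it requires no determinants or traces, whose direct evaluation takes one PDE solve per observation. The second part replaces an initial guess. We show that exact posterior samples at different noise levels can be coupled so that they form a very smooth curve. This curve can be followed from the prior to the posterior by polynomial extrapolation in $n^{o(1)}$ steps, without any need for successive posteriors to overlap.

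Several ideas are taken from earlier work. Lifting the posterior to a manifold is due to Au, Graham and Thiery \cite{agt}, and invariant dynamics are built from antisymmetric matrices in \cite{mcf}. Annealing through noisier copies of model-generated data is used for linear observations in \cite{xgp}. High-order integration of sampling dynamics appears in \cite{lsv}. The closest methodological precedent is \cite{openai}, where the time derivatives of stationary flows are controlled by integration by parts and by tensor norms over all splits of the indices. The pointwise bounds in the appendix adapt a standard argument from quantitative homogenisation; see \cite{cgq} for log-normal coefficients.

Section~\ref{sec:setup} states the assumptions and the model problem. Section~\ref{sec:calc} develops derivative estimates in Gaussian space, which are used in Section~\ref{sec:chain} to analyse the chain in continuous time. Section~\ref{sec:cost} contains the algorithm and the main theorems, and Section~\ref{sec:conc} discusses their limitations. The assumptions are verified for the model problem in Appendix~\ref{sec:app}.

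\section{Bayesian Inverse Problems}\label{sec:setup}

Let $G:\R^n\to\R^m$ be smooth, with $m\le n$. After whitening the prior and the noise, the data are
\begin{equation}\label{eq:data}
y=G(\xi)+w,
\end{equation}
where $\xi\sim\mu_0=N(0,I_n)$ and $w\sim N(0,I_m)$ are independent. The posterior $\mu^y$ has a density proportional to $\exp(-|y-G(\xi)|^2/2)$ with respect to $\mu_0$. We consider a family of such problems with $n\to\infty$. Throughout, the data are drawn from \eqref{eq:data}, and probabilities include this randomness.

\subsection{Notation and assumptions}

We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm. The letter $g$ denotes a standard Gaussian vector that is independent of everything else, and $\EE_g$ is the expectation over $g$ alone. All dimensions are polynomial in $n$.

An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $K$, it fails with probability at most $n^{-K}$ for large $n$. We write $X\prec a$ if $X\le n^\varepsilon a$ w.o.p.\ for every $\varepsilon>0$. Such statements are uniform in any further parameters.

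\begin{definition}\label{def:tame}\em
Let $Z$ be standard Gaussian in $\R^\nu$. A smooth vector-valued function $f$ on $\R^\nu$ is \emph{tame} if there are $c\ge1$ and $c'$ such that
\[
\sup_{|\tilde Z-Z|\le n^{-c}}|D^jf(\tilde Z)|\prec n^{c'}\qquad\text{for every } j\ge0 .
\]
We call $n^{-c}$ a \emph{radius} for $f$.
\end{definition}

The point of the definition is that $c$ and $c'$ do not depend on $j$. Sums, products and derivatives of tame functions are tame, with the same radius. With $J=DG(\xi)$, we make the following assumptions.

\medskip\noindent
{\bf Assumption A1.} (\emph{Smoothness}) The map $G$ is tame.

\medskip\noindent
{\bf Assumption A2.} (\emph{Spectral equivalence}) There is a deterministic matrix $\Gamma\succeq I$ such that the matrix $\Gamma^{-1/2}(I+JJ^T)\Gamma^{-1/2}$ and its inverse have norm $\prec1$.

\medskip\noindent
{\bf Assumption A3.} (\emph{Curvature}) There is an $\eta>0$ such that $\|D^2(g\cdot\Gamma^{-1/2}G)(\xi)\|\prec n^{-\eta}$.

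\medskip
All three assumptions concern the neighbourhood of a sample from the prior. None of them restricts the number of directions that are informed by the data.

\subsection{Model elliptic problem}\label{ssec:model}

Let $d\ge2$, and consider the periodic lattice $\Lambda=(\mathbb Z/L\mathbb Z)^d$. It has $n=dL^d$ edges $(x,i)$, joining $x$ to $x+e_i$. We write $\nabla z(x,i)=z(x+e_i)-z(x)$ and $\Delta=\nabla^T\nabla$. Products of edge fields are taken pointwise.

The permeability is $k=\exp(u)$, where $u=\cC^{1/2}\xi$. We assume that the covariance matrix $\cC$ commutes with translations and that, for a constant $C_0$ independent of $L$,
\begin{equation}\label{eq:cov}
\cC\succeq C_0^{-1}I,\qquad \max_e\sum_{e'}|\cC_{ee'}|\le C_0 .
\end{equation}
This holds when $u$ is a periodised Gaussian field with exponential or Mat\'ern covariance, evaluated at the edge midpoints. The variance, the smoothness and the correlation length (in mesh units) are arbitrary but fixed. The lower bound follows from Poisson summation on the half-integer lattice, since the spectral density is positive.

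The flow is driven by a unit mean pressure gradient. Thus $p=x_1+\chi$, where $\chi$ is periodic with mean zero, and
\begin{equation}\label{eq:pde}
\nabla^T(k\nabla p)=0,\qquad \nabla p=\mathbf e+\nabla\chi,\qquad \mathbf e(x,i)=\delta_{i1}.
\end{equation}
This is the standard finite difference scheme for Darcy flow. The pressure is observed at an arbitrary set of distinct nodes, with independent $N(0,\sigma^2)$ errors. If $S$ denotes restriction to these nodes, then subtracting the known linear part of $p$ gives \eqref{eq:data} with $G(\xi)=\sigma^{-1}S\chi$. We assume that
\begin{equation}\label{eq:noise}
\sigma\ge n^{\eta}\qquad\text{for some fixed }\eta>0 .
\end{equation}
After rescaling the domain to the unit cube, the correlation length is of order $L^{-1}$, and the noise level may be as small as $L^{-1+d\eta}$, up to a constant.

\begin{proposition}\label{prop:model}
Under \eqref{eq:cov} and \eqref{eq:noise}, Assumptions A1--A3 hold. This remains true if $S$ is any matrix with at most $L^d$ rows and $\|S\|\le1$.
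\end{proposition}

The next result shows that the posterior can be very far from the prior. Its left-hand side is the expected logarithm of the relative second moment of the weights in the ratio estimator of \cite{sst}.

\begin{proposition}\label{prop:info}
Let $S=I$ and $\sigma=n^\eta$, with $\eta<1/d$. For every $\varepsilon>0$ and large $n$,
\[
\EE\log\EE_{\mu_0}\Big[\Big(\frac{d\mu^y}{d\mu_0}\Big)^2\Big]\ \ge\ \EE\big[\mathrm{KL}(\mu^y\,\|\,\mu_0)\big]\ \ge\ n^{1-d\eta-\varepsilon}.
\]
\end{proposition}

Both propositions are proved in Appendix~\ref{sec:app}.

\section{Derivative Estimates in Gaussian Space}\label{sec:calc}

In this section, $\|\cdot\|_*$ is any seminorm bounded by $n^C|\cdot|$, and $a\ge n^{-C}$, for some fixed $C$. We use four classical facts.
\begin{itemize}
\item[(G1)] If $\ell$ is linear and $B$ is a matrix, then $\EE\|\ell(Bg)\|_*\le\|B\|\,\EE\|\ell(g)\|_*$ \cite{lt}.
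\item[(G2)] If $\ell$ is a vector-valued polynomial of fixed degree, then all moments of $\|\ell(g)\|_*$ are equivalent, with constants independent of the dimension \cite{lt}. For a random $\ell$ independent of $g$, the Paley--Zygmund inequality then shows that $\|\ell(g)\|_*\prec a$, $\EE_g\|\ell(g)\|_*\prec a$ and $\EE_g\|\ell(g)\|_*^2\prec a^2$ are equivalent.
\item[(G3)] Given matrices $B_i$, let $b^2=\max\{\|\sum B_iB_i^T\|,\|\sum B_i^TB_i\|\}$. Then $b^2\le\EE\|\sum g_iB_i\|^2\le Cb^2\log n$ \cite{tropp}.
\item[(G4)] For $q\ge1$, we have $\EE\|f(Z)-\EE f(Z)\|_*^q\le(\pi/2)^q\,\EE\|Df(Z)[g]\|_*^q$ \cite{pisier}.
\end{itemize}

The Gaussian divergence of a family $(f_i)_{i\le\nu}$ is $\delta(f_\cdot)=\sum_i(Z_if_i-\partial_if_i)$. To an antisymmetric matrix field $A$ we associate the vector field $X_A$, with $(X_A)_i=\delta(A_{i\cdot})$. By antisymmetry,
\begin{equation}\label{eq:lie}
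Df[X_A]=\delta\Big(\sum_iA_{i\cdot}\,\partial_if\Big),\qquad\text{and hence}\qquad
\EE\big[\psi\,Df[X_A]\big]=\EE[\nabla f\cdot A\nabla\psi]
\end{equation}
for scalar test functions $f$ and $\psi$. In particular, the flow of $X_A$ preserves the Gaussian measure whenever it is complete.

The following lemma is an analogue of Bernstein's inequality for polynomials. It says that differentiating a tame function costs nothing, in any norm.

\begin{lemma}\label{lem:bern}
Let $f$ and $(f_i)_{i\le\nu}$ be tame.
\begin{itemize}
\item[(i)] If $\|f\|_*\prec a$, then $\|Df[g]\|_*\prec a$.
\item[(ii)] If $\|\sum_ig_if_i\|_*\prec a$, then $\|\delta(f_\cdot)\|_*\prec a$.
\item[(iii)] If $\|f\|_*\prec a$, and $A$ is tame and antisymmetric with $\|A\|\prec1$, then $\|Df[X_A]\|_*\prec a$.
\item[(iv)] If $\|f\|_*\prec a$ and $r$ is a radius for $f$, then $\sup_{|\tilde Z-Z|\le r}\|f(\tilde Z)-f(Z)\|_*\prec ra$.
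\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal R=g\cdot\nabla_Z-Z\cdot\nabla_g$ be the generator of the rotations of the pair $(Z,g)$. We first show that if $U(Z,g)$ is tame and $\|U\|_*\prec a$, then $\|\mathcal RU\|_*\prec a$.

Fix $\varepsilon>0$ and an integer $l$, and let $r$ be a radius for $U$. Let $\Omega$ be the set of points on whose $r$-neighbourhood all derivatives of $U$ of order at most $2l$ are bounded by $n^{c'+1}$. Mollifying an indicator function gives a cut-off that equals one near $\Omega$, vanishes at distance $r$ from $\Omega$, and has polynomially bounded derivatives up to order $2l$. Let $\tilde U$ be its product with $U$. Since $\Omega$ has overwhelming probability, $\|D^j\tilde U\|_{L^2}\le2n^{c'+1}$ for $j\le2l$. On the $j$th Hermite chaos, $\mathcal R$ has norm $j$. Hence $\|\mathcal R^l\tilde U\|_{L^2}\le C_ln^{c'+1}$.

Let $\tilde U_t$ be the composition of $\tilde U$ with the rotation by the angle $t$, and let $h=n^{-\varepsilon}$. A finite difference formula gives
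\[
\Big\|\mathcal R\tilde U-h^{-1}\sum_{j<l}\beta_j\tilde U_{jh}\Big\|_{L^2}\le C_l\,h^{l-1}n^{c'+1},
\]
where the weights $\beta_j$ depend only on $l$. Rotations preserve the measure, so each $\|\tilde U_{jh}\|_*\prec a$. The claim follows from Markov's inequality on taking $l$ large.

For (i), take $U=f(Z)$. For (ii), take $U=\sum_ig_if_i(Z)$, note that $\EE_g\mathcal RU=-\delta(f_\cdot)$, and use (G2). For (iii), we have $\|Df[Ag]\|_*\prec a$ by (i), (G1) and (G2), so that (ii) applies to \eqref{eq:lie}. For (iv), iterating (i) gives $\EE_{g_1,\dots,g_j}\|D^jf[g_1,\dots,g_j]\|_*\prec a$. By (G1) with $B$ of rank one, the $j$th Taylor term of $f$ is therefore $\prec r^ja$, uniformly on the ball. The remainder of order $j$ is $\prec n^{C+c'}r^j$, which is negligible for large $j$.
\end{proof}

For a matrix field $B$, let $[B]_j$ be the operator norm of the block row formed by all the matrices $\partial_{i_1}\cdots\partial_{i_j}B$.

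\begin{lemma}\label{lem:inv}
If $B$ is tame and $\|B\|\prec1$, then $[B]_j\prec1$ for every $j$, uniformly on the ball in Definition~\ref{def:tame}. If in addition $B$ is invertible and $\|B^{-1}\|\prec1$, then $B^{-1}$ is tame.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:bern}(i), (G2) and the lower bound in (G3) give $[B]_1\prec1$. We iterate this on the block rows, and use Lemma~\ref{lem:bern}(iv) to extend these bounds, and the bound on $B^{-1}$, to the ball. The derivatives of $B^{-1}$ are sums of products of $B^{-1}$ and derivatives of $B$, and block row norms are submultiplicative. Hence $[B^{-1}]_j\prec1$ on the ball. Finally, $|D^jB^{-1}|$ is at most $[B^{-1}]_j$ times the square root of the number of rows of $B$.
\end{proof}

\begin{lemma}\label{lem:flow}
Let $A_t$, for $0\le t\le t_*\prec1$, be uniformly tame antisymmetric fields that are constant in $t$ on each of polynomially many intervals. Suppose that $X_t=X_{A_t}$ has a complete flow $\Phi_t$, with Jacobian $M_t$, and that
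\[
\|DX_t\|\prec1,\qquad \sup_t\big(\|M_t\|+\|M_t^{-1}\|\big)\prec1 .
\]
Then $M_t$ and $M_t^{-1}$ are tame, and $f\circ\Phi_t$ is tame for every tame $f$.
\end{lemma}

\begin{proof}
Each $\Phi_t(Z)$ is standard Gaussian, and $X_t$ is polynomially bounded on the balls in Definition~\ref{def:tame}. By a union bound over a polynomially fine grid of times, these balls cover w.o.p.\ a tube of radius $n^{-c}$ around the whole trajectory, for a fixed $c$. In this tube, $[DX_t]_j\prec1$ for every $j$, by Lemma~\ref{lem:inv}.

The propagators $M_tM_{t'}^{-1}$ have norm $\prec1$. By variation of constants and continuity, every trajectory that starts within $n^{-c-1}$ of $Z$ stays in the tube, and its propagators also have norm $\prec1$. Along such a trajectory, $D^j\Phi_t$ solves the linearised equation with a source consisting of terms
\[
D^lX_t\,(D^{j_1}\Phi_t\otimes\cdots\otimes D^{j_l}\Phi_t),\qquad l\ge2,\quad j_1+\dots+j_l=j .
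\]
By induction on $j\ge1$, these terms and $D^j\Phi_t$ have norm $\prec1$ as operators on $(\R^\nu)^{\otimes j}$. Thus $M_t$ is tame, and so is $M_t^{-1}$ by Lemma~\ref{lem:inv}. The chain rule gives $|D^j(f\circ\Phi_t)|\prec\max_{l\le j}|D^lf|\circ\Phi_t$ on the same ball.
\end{proof}

\section{Sampling Method}\label{sec:chain}

In this section, Assumptions A1--A3 are in force. Let $w'$ be an independent copy of $w$. For $\theta\ge0$, define the noisier data $y_\theta=y+w'\sinh\theta$. With $N=n+m$, we then have
\begin{equation}\label{eq:path}
y_\theta=F_\theta(x^\theta),\qquad F_\theta(\xi,w)=G(\xi)+w\cosh\theta,\qquad
x^\theta=\Big(\xi,\frac{w+w'\sinh\theta}{\cosh\theta}\Big),
\end{equation}
and $x^\theta$ is standard Gaussian in $\R^N$ for each $\theta$. The algorithm draws $w'$, so it knows $y_\theta$, but it does not know $x^\theta$. We omit $\theta$ from the notation when it is fixed.

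\subsection{An invariant flow without determinants}

Let
\[
\Sigma=DF\,DF^T=JJ^T+I\cosh^2\theta,\qquad Q=\Sigma^{-1/2}DF,\qquad P=Q^TQ,\qquad T=I-P .
\]
Then $T(x)$ is the orthogonal projection onto the tangent space of the level set of $F$ through $x$. We introduce a momentum $v\in\R^N$, set $z=(x,v)$ and $Y=D_x(Tv)$, and consider
\begin{equation}\label{eq:ode}
\dot z=V(z)=A(z)z,\qquad A=\begin{pmatrix}0&T\\-T&Y-Y^T\end{pmatrix}.
\end{equation}
The flow conserves $|z|$, since $A$ is antisymmetric, and it conserves $F(x)$, since $\dot x=Tv$. From $Y_{ij}=\sum_l\partial_jT_{il}v_l$ and $\tr T=n$, we obtain $\sum_j\partial_{v_j}(Y_{ij}-Y_{ji})=\sum_j\partial_jT_{ij}$. The rows of $A$ are therefore divergence free. It follows that $V=X_A$, and that the flow preserves the Gaussian measure. The flow is reversed by $v\mapsto-v$.

Write $H(a)=\Sigma^{-1/2}D^2F[a,\cdot\,]$, and let $H^\lambda$ be the symmetric matrix with $H^\lambda a=H(a)^T\lambda$. Differentiating the projection gives
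\begin{equation}\label{eq:DT}
DT[a]=-Q^TH(a)T-TH(a)^TQ .
\end{equation}
With $\lambda=\Sigma^{-1}DFv$, it follows that
\begin{equation}\label{eq:eval}
Yv=-DF^T\Sigma^{-1}D^2F[v,Tv]-T(\lambda\cdot D^2F)v,\qquad Y^Tv=-2(\lambda\cdot D^2F)Tv .
\end{equation}
Evaluating $V$ thus takes a fixed number of directional derivatives of $G$ and solves with $\Sigma$.

By A2 we have $\|\Gamma^{1/2}\Sigma^{-1/2}\|\prec1$. Since $|H(a)|^2=\EE_g|H^ga|^2$, Assumption A3, (G1) and (G2) give
\begin{equation}\label{eq:small}
\|H^g\|\prec n^{-\eta},\qquad \sup_{|a|=1}\big(|H(a)|+|DT[a]|\big)\prec n^{-\eta}.
\end{equation}

\begin{lemma}\label{lem:A}
For every $j\ge0$, the field $\partial_\theta^jA$ is tame, and $\|\partial_\theta^jA\|+\|\partial_\theta^jDV\|\prec1$.
\end{lemma}

\begin{proof}
Let $B=(\Gamma+I\sinh^2\theta)^{-1/2}DF$. By A1 and A2, $B$ is tame and $\|(BB^T)^{\pm1}\|\prec1$, uniformly in $\theta$. Hence $P=B^T(BB^T)^{-1}B$ is tame, by Lemma~\ref{lem:inv}. If $E$ is the projection onto the noise coordinates, then $\partial_\theta DF=\tanh\theta\,DF\,E$, and so $\partial_\theta T=-\tanh\theta\,(TEP+PET)$. Thus $T'=\partial_\theta^jT$ is a polynomial in $T$ and $E$ with bounded coefficients. In particular it is tame, $\|T'\|\prec1$, and $\sup_{|a|=1}|DT'[a]|\prec1$ by \eqref{eq:small}.

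Call a tensor \emph{balanced} if, for every split of its indices into two non-empty groups, the resulting matrix has norm $\prec1$. The tensor $DT'$ is balanced: we have just bounded one split, and the other two are bounded by Lemma~\ref{lem:inv}. Every split of $D^2T'$ arises from a split of $DT'$ by adding a derivative index to one side. Hence $D^2T'$ is balanced, again by Lemma~\ref{lem:inv}. By (G3), contracting one index of a balanced tensor of order at least three with an independent Gaussian vector gives a balanced tensor.

Let $A'=\partial_\theta^jA$. Contracting with $v$ shows that $\|A'\|\prec1$ and that $DA'$ is balanced. Contracting with $g$ then gives $\|D(A'g)\|\prec1$. Since $\partial_l(X_{A'})_i=A'_{il}+\delta(\partial_lA'_{i\cdot})$, Lemma~\ref{lem:bern}(ii) bounds $\partial_\theta^jDV=DX_{A'}$.
\end{proof}

\subsection{Contraction}

Let $0<\alpha<\eta/2$, and set
\[
\tau=n^{-\alpha},\qquad s=\lceil\tau^{-2}\log^2n\rceil .
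\]
Given $x_0$ and independent standard Gaussian momenta $\bv=(v_1,\dots,v_s)$, let $x_j$ be the position reached by \eqref{eq:ode} at time $\tau$ from $(x_{j-1},v_j)$. We write $\Psi_\theta(x_0;\bv)=x_s$.

The exponent $\alpha$ is chosen last. For quantities that depend on it, $X\prec a$ means the following: for all $\varepsilon$ and $K$ there is an $\alpha_0>0$ such that, for each $\alpha\le\alpha_0$, we have $\PP(X>n^\varepsilon a)\le n^{-K}$ for large $n$. Overwhelming probability is understood in the same way. With this convention $s\prec1$, and the exponents in Definition~\ref{def:tame} do not depend on $\alpha$. Section~\ref{sec:calc} remains valid, because each conclusion there, for given $\varepsilon$ and $K$, uses only finitely many instances of the hypotheses.

Let $x_0$ be standard Gaussian. Write $T_j=T(x_j)$ and $P_j=P(x_j)$, and let $R_{ij}=\partial x_j/\partial x_i$ for $0\le i\le j\le s$. Conservation of $F$ gives
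\begin{equation}\label{eq:cons}
DF(x_j)R_{ij}=DF(x_i),
\end{equation}
so that $R_{ij}$ maps tangent vectors to tangent vectors.

\begin{lemma}\label{lem:contr}
We have $\|R_{ij}T_i\|\prec e^{-\tau^2(j-i)/4}$ and $\|R_{ij}\|\prec1$.
\end{lemma}

\begin{proof}
\emph{One step.} In this part, $O(\cdot)$ denotes a bound in operator norm that holds w.o.p.\ up to a factor which is $\prec1$ and independent of $\alpha$. Let $\cD f=Df[V]$. By Lemmas~\ref{lem:A} and~\ref{lem:bern}(iii), we have $\|\cD^lDV\|\prec1$ for every $l$. Taylor expansion of the linearised flow therefore gives
\[
R_{01}=I+\tau Y+\tfrac12\tau^2Y'+O(\tau^3),\qquad Y'=D_x(\cD^2x)=O(1).
\]
By \eqref{eq:DT}, $TYT=-TH^{Qv}T$. This is $O(n^{-\eta})$, since $Qv$ is standard Gaussian given $x$. Hence
\begin{equation}\label{eq:E}
\cE:=T(R_{01}^TR_{01}-I)T=\tau^2\cE'+O(\tau^3),\qquad \cE'=T\big(Y^TY+\tfrac12(Y'+Y'^T)\big)T=O(1).
\end{equation}
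We claim that
\begin{equation}\label{eq:ricci}
\EE_v\cE'=-T+O(n^{-\eta}).
\end{equation}
First, $\EE_v|Ya|^2=|DT[a]|^2$, so $\EE_vY^TY=O(n^{-2\eta})$ by \eqref{eq:small}. Next,
\[
\cD^2x=DT[Tv]v-Tx+T(Y-Y^T)v .
\]
Using $(\partial_lT)T=P\,\partial_lT$ and $\tr T=n$, we obtain $\EE_v\cD^2x=P\dv T-Tx+T\dv T=\dv T-Tx$. Write $Y=\sum_lv_lY_l$. Differentiating in $x$ gives $\EE_vY'=-T-\delta(Y_\cdot)$, and
\[
T\delta(Y_\cdot)T=\delta(TY_\cdot T)+\sum_l\big((\partial_lT)Y_lT+TY_l\,\partial_lT\big).
\]
The first term on the right is $O(n^{-\eta})$ by Lemma~\ref{lem:bern}(ii). Uniformly over unit tangent vectors $a$, we have $\sum_l|(\partial_lT)a|^2=|H(a)|^2\prec n^{-2\eta}$ and $\sum_l(|Y_la|^2+|Y_l^Ta|^2)\prec1$. By the Cauchy--Schwarz inequality, the quadratic form of the second term is $\prec n^{-\eta}$ on such vectors. This proves \eqref{eq:ricci}.

\emph{Tangent vectors.} We use Schatten moments, as in \cite{hntw}. Fix $i$ and an integer $q\ge1$, and let $W_j=R_{ij}T_iR_{ij}^T$. Let $\cE$ and $\cE'$ now refer to the step from $x_j$ to $x_{j+1}$. If $\|\cE\|\le1$, H\"older's inequality for Schatten norms gives
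\[
\tr W_{j+1}^q=\tr\big((I+\cE)W_j\big)^q\le(1+2^q\|\cE\|^2)\tr W_j^q+q\tr(\cE W_j^q).
\]
Let $\Omega_j$ be the event that $\|\cE\|\le\tau^{3/2}$ and $\|\cE-\tau^2\cE'\|\le\tau^{5/2}$. Let $\Omega_j'$ be the event, determined by $x_j$, that $\EE_v[1_{\Omega_j}\cE']\preceq-\frac34T_j$. The first event holds w.o.p.\ by \eqref{eq:E}. So does the second, by \eqref{eq:ricci} and the Cauchy--Schwarz inequality, because $\EE_v\|\cE'\|^2\prec1$ by (G2) and $\PP(\Omega_j^c\mid x_j)\le n^{-1}$ w.o.p. On $\Omega_j'$, and for large $n$,
\[
\EE_v\big[1_{\Omega_j}\tr W_{j+1}^q\big]\le(1-q\tau^2/2)\tr W_j^q .
\]
The expectation of $\|R_{ij}T_i\|^{2q}$ on the intersection of all these events is therefore at most $Ne^{-q\tau^2(j-i)/2}$. Since $q$ is arbitrary, the first claim follows.

\emph{General vectors.} By \eqref{eq:cons} and A2, we have $\|P_jR_{ij}\|=\|\Sigma(x_j)^{-1/2}\Sigma(x_i)^{1/2}\|\prec1$. Telescoping the matrices $R_{lj}P_lR_{il}$ in $l$, and using $P_lR_{l-1,l}T_{l-1}=0$, gives
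\[
R_{ij}=R_{ij}T_i+P_jR_{ij}+\sum_{l=i+1}^j(R_{lj}T_l)\,R_{l-1,l}\,(P_{l-1}R_{i,l-1}).
\]
Every term has norm $\prec1$, and there are at most $s+2\prec1$ of them.
\end{proof}

Lemma~\ref{lem:contr} concerns only infinitesimal perturbations of a typical point. Integrating it along the trajectory of the chain itself gives the global statement that we need.

\begin{lemma}\label{lem:sync}
Let $x$, $\bv$ and $\bv'$ be independent and standard Gaussian. For every $K$, w.o.p.,
\[
|\Psi(\Psi(x;\bv);\bv')-\Psi(x;\bv')|\le n^{-K}.
\]
\end{lemma}

\begin{proof}
The trajectory $x(t)$ driven by $\bv$ joins $x$ to $\Psi(x;\bv)$. It has tangent velocity and length $\prec\sqrt n$. Each $x(t)$ is standard Gaussian and independent of $\bv'$, so Lemma~\ref{lem:contr} gives
\[
\|D\Psi(x(t);\bv')\,T(x(t))\|\prec e^{-(\log^2n)/4}.
\]
We apply this on a polynomially fine grid of times. By the perturbation argument in the proof of Lemma~\ref{lem:flow}, $D\Psi\,T$ is polynomially Lipschitz near the grid points. Its norm is therefore at most $n^{-K-1}$ along the whole trajectory, and we integrate.
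\end{proof}

\subsection{Dependence on the noise level}

Let $\Xi_\theta\in\R^n$ be the parameter component of $\Psi_\theta(x^\theta;\bv)$. The chain preserves both the Gaussian measure and $F_\theta$. Hence $(\Xi_\theta,y_\theta)$ has the same law as $(\xi,y_\theta)$. In particular, \emph{the conditional law of $\Xi_0$ given $y$ is exactly $\mu^y$}. The next result shows that all derivatives of the curve $\theta\mapsto\Xi_\theta$ obey the same bound.

\begin{proposition}\label{prop:smooth}
For all fixed $l$ and $C$, we have $\sup_{0\le\theta\le C\log n}|\partial_\theta^l\Xi_\theta|\prec\sqrt n$.
\end{proposition}

\begin{proof}
We view the whole construction as a single flow $\Phi_t$ acting on $Z=(\xi,w,w',\bv)$. The first stage rotates $(w,w')$ by the angle $\arctan\sinh\theta$ in unit time, which produces $x^\theta$. All derivatives of this angle are bounded. The $j$th subsequent stage applies \eqref{eq:ode} to $(x,v_j)$ for time $\tau$. The generators have the form $X_t=X_{A_t}$, and they satisfy the bounds of Lemma~\ref{lem:A}.

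Apart from the initial rotation, the Jacobian $M_t$ at the end of a stage consists of $O(s^2)$ blocks. Each non-trivial block is a product of at most one matrix $R_{ij}$ and at most two blocks of one-step Jacobians. Hence $\|M_t\|\prec1$. By reversibility, the inverse map is a chain of the same kind, with the order and the signs of the momenta reversed, and it is evaluated at the Gaussian point $\Phi_t(Z)$. Hence $\|M_t^{-1}\|\prec1$ as well. Gronwall's inequality extends both bounds to all $t$, so Lemma~\ref{lem:flow} applies.

Since $\Sigma\succeq I$, the derivatives of $A$ in $(z,\theta)$ are polynomially bounded, for all $\theta$ at once, wherever $z$ and the derivatives of $G$ are. The perturbation argument of Lemma~\ref{lem:flow} therefore also covers polynomially small changes of $\theta$. Thus, w.o.p., each quantity below is polynomially Lipschitz in $(t,\theta)$ within each stage. By a union bound over a grid, estimates for fixed $(t,\theta)$ hold simultaneously in $(t,\theta)$.

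By variation of constants,
\[
\partial_\theta\Phi_t=M_t\int_0^tM_r^{-1}X_{\partial_\theta A_r}(\Phi_r)\,dr .
\]
The second identity in \eqref{eq:lie} characterises $X_A$, and $\Phi_r$ preserves the Gaussian measure. Changing variables in that identity gives $M_r^{-1}X_B(\Phi_r)=X_{M_r^{-1}B(\Phi_r)M_r^{-T}}$ for every antisymmetric field $B$. Hence, for any smooth family $f=f_\theta$,
\begin{equation}\label{eq:transport}
\partial_\theta(f\circ\Phi_t)=(\partial_\theta f)\circ\Phi_t+D(f\circ\Phi_t)[X_{B_t}],\qquad
B_t=\int_0^tM_r^{-1}(\partial_\theta A_r)(\Phi_r)M_r^{-T}\,dr .
\end{equation}

We prove the following statement by induction on $l$. \emph{If all $\theta$-derivatives of $f$, including $f$ itself, are tame and $\prec a$ in a given seminorm, then $\partial_\theta^l(f\circ\Phi_t)$ is tame and $\prec a$ in that seminorm.} For $l=0$, this follows from Lemma~\ref{lem:flow} and the invariance of the measure.

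Suppose that the statement holds up to order $l$. By Lemma~\ref{lem:A}, it applies to $f=DX_r$ and $f=\partial_\theta A_r$, in the operator norm and with $a=1$. Differentiating $\dot M_t=DX_t(\Phi_t)M_t$ gives, for $j\ge1$,
\[
\partial_\theta^jM_t=M_t\int_0^tM_r^{-1}\sum_{i<j}\binom ji\,\partial_\theta^{j-i}(DX_r\circ\Phi_r)\,\partial_\theta^iM_r\,dr .
\]
Thus $\partial_\theta^jM_t$ is tame with norm $\prec1$ for $j\le l$. By the product rule, the same is true of $\partial_\theta^jM_t^{-1}$ and of the antisymmetric field $\partial_\theta^jB_t$. Differentiating \eqref{eq:transport} $l$ times gives
\[
\partial_\theta^{l+1}(f\circ\Phi_t)=\partial_\theta^l\big((\partial_\theta f)\circ\Phi_t\big)+\sum_{j\le l}\binom lj D\big(\partial_\theta^{l-j}(f\circ\Phi_t)\big)\big[X_{\partial_\theta^jB_t}\big].
\]
Every term is tame, and is $\prec a$ by the induction hypothesis and Lemma~\ref{lem:bern}(iii). This completes the induction. The proposition is the case $f(Z)=\xi$.
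\end{proof}

\section{Mean Square Error and Computational Complexity}\label{sec:cost}

We count real arithmetic operations, evaluations of elementary functions and scalar Gaussian draws at unit cost. A \emph{Gauss--Newton call} at $\xi$ is an evaluation of $G$, $Ja$, $J^T\lambda$, $D^2G[a,a']$ or $(\lambda\cdot D^2G)a$, or the solution of one linear system with matrix $JJ^T+tI$, $t\ge1$. All calls may be inexact, with errors bounded by a sufficiently large negative power of $n$.

\subsection{Time discretisation}

Fix $\varepsilon>0$ and let $h=n^{-\varepsilon}$. We integrate \eqref{eq:ode} over $[0,\tau]$ by the $l$-step Adams--Bashforth method on the graded mesh $t_i=\tau(1+h)^{i-i_*}$, for $-l<i\le i_*$. For $i\le0$, we set $\hat z_i$ equal to the initial value. For $i\ge0$, the increment $\hat z_{i+1}-\hat z_i$ is the integral over $[t_i,t_{i+1}]$ of the polynomial that interpolates the last $l$ computed values of $V$. Let $\widehat\Psi_\theta$ be the resulting approximation of $\Psi_\theta$.

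\begin{lemma}\label{lem:disc}
There is a constant $c_0$, independent of $\varepsilon$, with the following property. For every $K$, we can choose a fixed $l$ and $i_*=O(n^\varepsilon\log n)$ such that, for independent standard Gaussian $x$ and $\bv$, w.o.p.,
\[
|\widehat\Psi(x+e;\bv)-\Psi(x;\bv)-R_{0s}e|\le n^{c_0}|e|^2+n^{-K}\qquad\text{for all }|e|\le n^{-c_0}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:bern}(iii) gives $|\cD^lV|\prec\sqrt n$ for every $l$, and all these functions have the same radius as $V$. By Lemma~\ref{lem:bern}(iv), there is therefore a tube around the exact trajectory, of radius $n^{-c}$ with $c$ independent of $l$, in which w.o.p.
\[
|\cD^lV|\le n,\qquad |V|\le n,\qquad \tau\|DV\|\le1,\qquad |D^2V|\le n^{c}.
\]
Consider one step of the chain, started at a point $\hat x_{j-1}$ within $n^{-c-1}$ of $x_{j-1}$. The exact solution from this point stays in the tube. Any $l$ consecutive mesh points are quasi-uniform, so the quadrature weights are bounded by $C_l(t_{i+1}-t_i)$. By the discrete Gronwall inequality, the numerical solution differs from this exact solution by at most $C_ln(t_0+h^l)$. We may assume that $K\ge c_0$, and we choose $l$ and $i_*$ so that $t_0+h^l\le n^{-K-3}$.

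The errors $e_j=\hat x_j-x_j$ then satisfy $|e_j-R_{j-1,j}e_{j-1}|\le Cn^c|e_{j-1}|^2+n^{-K-1}$. Since $\|R_{ij}\|\prec1$ and $s\prec1$, the claim follows by variation of constants and induction on $j$, with $c_0=c+2$.
\end{proof}

\subsection{The general case}

Let $\iota_\theta(\xi)=(\xi,(y_\theta-G(\xi))/\cosh\theta)$ be the lift of $\xi$ to the level set $F_\theta=y_\theta$. The algorithm is as follows.
\begin{enumerate}
\item Draw $w'$ and two independent sequences of momenta $\bv$ and $\bv'$. They are reused at every noise level. Let $\theta_j=jh$ and $j_*=\lceil Ch^{-1}\log n\rceil$.
\item For $j_*<j\le j_*+l$, set $\hat\xi_j=\sum_{i=1}^s\sin\tau\,(\cos\tau)^{s-i}\,v_i^\xi$, where $v_i^\xi$ is the parameter component of $v_i$.
\item For $j=j_*,\dots,0$, extrapolate $\hat\xi_{j+1},\dots,\hat\xi_{j+l}$ to $\theta_j$ by a polynomial of degree $l-1$, and call the result $\tilde\xi_j$. With $\theta=\theta_j$, let $\hat\xi_j$ be the parameter component of
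\begin{equation}\label{eq:corr}
\widehat\Psi_\theta\big(\widehat\Psi_\theta(\iota_\theta(\tilde\xi_j);\bv');\bv\big).
\end{equation}
\item Return $\hat\xi_0$.
\end{enumerate}

\begin{theorem}\label{thm:general}
Suppose that Assumptions A1--A3 hold, and let $\varepsilon',K>0$. The parameters of the algorithm can be chosen so that it uses $O(n^{\varepsilon'})$ Gauss--Newton calls and $O(n^{1+\varepsilon'})$ further operations, and so that, for large $n$,
\[
\PP\big(|\hat\xi_0-\Xi_0|>n^{-K}\big)\le n^{-K}.
\]
Here the conditional law of $\Xi_0$ given $y$ is the posterior $\mu^y$.
\end{theorem}

\begin{proof}
We first show that \eqref{eq:corr} squares the error. There is a constant $c_1$ such that, for any prescribed $K'$ and a sufficiently accurate $\widehat\Psi$, w.o.p.,
\begin{equation}\label{eq:square}
e:=|\tilde\xi_j-\Xi_\theta|\le n^{-c_1}\quad\Longrightarrow\quad|\hat\xi_j-\Xi_\theta|\le n^{c_1}e^2+n^{-K'}.
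\end{equation}
Let $x=\Psi(x^\theta;\bv)=\iota_\theta(\Xi_\theta)$ and $x'=\Psi(x^\theta;\bv')$. Both points are standard Gaussian. The first is independent of $\bv'$, and the second is independent of $\bv$. By A1, $\iota_\theta(\tilde\xi_j)-x$ is the sum of a tangent vector of length at most $n^ce$ and a remainder of length at most $n^ce^2$, for a fixed $c$. By Lemma~\ref{lem:contr}, $R_{0s}$ contracts the tangent vector by more than any power of $n$.

Lemmas~\ref{lem:disc} and~\ref{lem:sync} now show that the inner map in \eqref{eq:corr} returns $x'$, up to an error of the form in \eqref{eq:square}. We apply Lemma~\ref{lem:disc} at $x'$, and Lemma~\ref{lem:sync} with $\bv$ and $\bv'$ exchanged. Since $\|R_{0s}\|\prec1$, the outer map returns $x$, up to an error of the same form. This proves \eqref{eq:square}.

We may assume that $K\ge2c_1+3$, and we take $K'=K+1$. Next we consider the starting values. Along the exact trajectory, $\|P-E\|$ and $|DT|$ are w.o.p.\ at most $n^c/\cosh\theta$, with $c$ independent of $\theta$. Up to errors of this form, the parameter components of \eqref{eq:ode} therefore solve $\dot\xi=v^\xi$, $\dot v^\xi=-\xi$. Moreover, $(\cos\tau)^s\le e^{-(\log^2n)/2}$. If $C$ is large enough, it follows that
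\begin{equation}\label{eq:ind}
|\hat\xi_j-\Xi_{\theta_j}|\le n^{-K}
\end{equation}
holds w.o.p.\ for the indices in Step~2.

Suppose that \eqref{eq:ind} holds for $j+1,\dots,j+l$. The absolute values of the extrapolation weights sum to less than $2^l$. By Proposition~\ref{prop:smooth},
\[
|\tilde\xi_j-\Xi_{\theta_j}|\le2^ln^{-K}+nh^l\le n^{1-K},
\]
provided that $l\varepsilon\ge K+1$. Now \eqref{eq:square} gives \eqref{eq:ind} for $j$. By induction and a union bound, \eqref{eq:ind} holds w.o.p.\ for $j=0$.

Finally, we choose $\alpha\le\varepsilon$ so small that the failure probability is at most $n^{-K}$. The number of evaluations of $V$ is $O(j_*s\,i_*)=O(n^{5\varepsilon})$. By \eqref{eq:eval}, each takes $O(1)$ calls and $O(n)$ further operations. It remains to set $\varepsilon=\varepsilon'/5$.
\end{proof}

\subsection{The model problem}

Let the quantity of interest $\phi(u)$ satisfy
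\begin{equation}\label{eq:phi}
|\phi(u)|+|D\phi(u)|\le n^Ce^{C\|u\|_\infty}
\end{equation}
for some fixed $C$. Point values of the pressure, fluxes, the effective permeability and powers of these quantities all satisfy \eqref{eq:phi}. We run the algorithm $R$ times, with the same data and independent random numbers. Let $\hat u^{(i)}$ be the $i$th value of $\cC^{1/2}\hat\xi_0$, with its entries clipped to $[-\log n,\log n]$, and set $\widehat Q_R=R^{-1}\sum_i\phi(\hat u^{(i)})$.

\begin{theorem}\label{thm:darcy}
Consider the model problem of Section~\ref{ssec:model}, under \eqref{eq:cov} and \eqref{eq:noise}, and let $\varepsilon,K>0$. For large $n$, a posterior sample with the accuracy stated in Theorem~\ref{thm:general} can be computed in $O(n^{1+\varepsilon})$ operations. Furthermore, $\widehat Q_R$ can be computed in $O(Rn^{1+\varepsilon})$ operations, with
\[
\EE\Big[\big(\widehat Q_R-\EE_{\mu^y}[\phi]\big)^2\Big]^{1/2}\le\Big(\frac{\VV_{\mu_0}[\phi]}{R}\Big)^{1/2}+n^{-K}.
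\]
All constants are independent of $\sigma$ and of the number and the positions of the observations.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:model}, Theorem~\ref{thm:general} applies, so we need to bound the cost of one call. A sparse, symmetric, diagonally dominant system can be solved to accuracy $n^{-K'}$, with probability $1-n^{-K'}$, in time linear in its number of non-zero entries up to logarithmic factors \cite{st}. The matrix $\cC^{1/2}$ is applied by the fast Fourier transform. By \eqref{eq:der1} and \eqref{eq:der2} below, $G$ and its directional derivatives require a fixed number of such operations.

For the systems with matrix $\Sigma$, we use Richardson iteration, preconditioned by $\Gamma+I\sinh^2\theta$. Here $\Gamma=I+\sigma^{-2}S\Delta^+S^T$ is the matrix constructed in the appendix. The spectral equivalence in A2 holds throughout the tubes in which the iterates lie, by Lemma~\ref{lem:bern}(iv). Hence $O(n^{\varepsilon/3})$ iterations suffice. In the preconditioner, we replace $\Delta^+$ by $(\Delta+L^{-2}I)^{-1}-L^{2-d}\mathbf 1\mathbf 1^T$, which is spectrally equivalent to it. The Woodbury and Sherman--Morrison formulae then reduce its inversion to solves with
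\[
\Delta+L^{-2}I+(\sigma\cosh\theta)^{-2}S^TS .
\]
This matrix is sparse and diagonally dominant. All condition numbers are polynomial in $n$, so polynomially accurate inner solves suffice. Taking $\varepsilon'=\varepsilon/3$ in Theorem~\ref{thm:general} proves the cost bounds.

Conditionally on $y$, take $R$ independent copies of the pair $(\hat\xi_0,\Xi_0)$. The average of $\phi$ over the exact samples has mean square error $\EE[\VV_{\mu^y}[\phi]]/R\le\VV_{\mu_0}[\phi]/R$. An exact sample $u=\cC^{1/2}\Xi_0$ has the prior as its marginal law. Thus $\|u\|_\infty\le\log n$ w.o.p., and $\phi(u)$ has polynomially bounded moments. On the cube $\|u\|_\infty\le\log n$, the function $\phi$ is polynomially bounded and polynomially Lipschitz. If Theorem~\ref{thm:general} is applied with a sufficiently large exponent, it follows that $\|\phi(\hat u)-\phi(u)\|_{L^2}\le n^{-K}$. The triangle inequality completes the proof.
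\end{proof}

For comparison, the Monte Carlo estimator of the \emph{prior} expectation has root mean square error $(\VV_{\mu_0}[\phi]/R)^{1/2}$ and costs at least $Rn$ operations.

\section{Conclusions and further work}\label{sec:conc}

For log-normal Darcy flow over many correlation lengths, we have shown that conditioning on the data increases the cost of a sample by at most a factor $n^\varepsilon$. This holds for any variance and any set of observation points. It includes cases in which the weights of the prior-based ratio estimator have relative second moment $\exp(n^{1-\varepsilon})$, in the sense of Proposition~\ref{prop:info}.

The result has three limitations. First, it concerns data drawn from the model, and says nothing about misspecified data. Second, it concerns the discrete problem with a fixed number of mesh points per correlation length, under the noise condition \eqref{eq:noise}. It therefore does not contain the results of \cite{nw,wang} on the small-noise limit for smooth coefficients. Third, the constants grow rapidly as $\varepsilon\to0$. We have not tested the algorithm numerically, and we make no claim about its efficiency on moderate meshes.

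Two natural next steps are to reach $\eta=0$, where the data resolve individual cells, and to combine the sampler with multilevel or quasi-Monte Carlo estimators.

\appendix

\section{Proof of Assumptions A1--A3 for the Model Problem}\label{sec:app}

Let $\varkappa=e^{\|u\|_\infty}$. By \eqref{eq:cov}, every moment of $\varkappa$ is $n^{o(1)}$. Each random variable below is bounded by a power of $n\varkappa$ times a polynomial in Gaussian variables. For such variables and $a\ge n^{-C}$, the relation $X\prec a$ is equivalent to $\|X\|_{L^q}=O(n^\varepsilon a)$ for all $q$ and $\varepsilon$.

Define $\Pi=\nabla(\nabla^Tk\nabla)^+\nabla^T$, so that $\|\Pi\|\le\varkappa$ and $\nabla\chi=-\Pi k\mathbf e$. Derivatives with respect to $u$, in the direction $a$, are given by
\begin{equation}\label{eq:der1}
D_u\Pi[a]=-\Pi ka\Pi,\qquad D_u(\nabla p)[a]=-\Pi(ka\nabla p).
\end{equation}
For a function $\rho$ on $\Lambda$, let $X=\langle\rho,\chi\rangle$ and $b=\Pi\nabla\Delta^+\rho$. Then
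\begin{equation}\label{eq:der2}
\begin{aligned}
D_uX[a]&=-\langle b,ka\nabla p\rangle,\\
D_u^2X[a,a']&=-\langle b,kaa'\nabla p\rangle+\langle kab,\Pi ka'\nabla p\rangle+\langle ka'b,\Pi ka\nabla p\rangle .
\end{aligned}
\end{equation}
The field $k$ is tame, since $|D^jk_e|\le C_0^{j/2}k_e$. If $U$ is an isometry onto the range of $\nabla$, then $\Pi=U(U^TkU)^{-1}U^T$, and this is tame by Lemma~\ref{lem:inv}. Hence $\chi$ is tame, which proves A1.

\subsection{Pointwise bounds and Assumption A3}

\begin{lemma}\label{lem:sup}
Let $f$ be an edge field that depends smoothly on $\xi$, and possibly on an independent Gaussian vector, and let $b=\Pi f$. If $\|f\|_\infty+\|D_\xi f\|+\|\EE_\xi b\|_\infty\prec1$, then $\|b\|_\infty+\|D_\xi b\|\prec1$.
\end{lemma}

\begin{proof}
We have $b=\nabla z$, where $\nabla^T(k\nabla z-f)=0$. By \eqref{eq:der1},
\begin{equation}\label{eq:Db}
\|D_\xi b\|\le C\varkappa^2(\|D_\xi f\|+\|b\|_\infty),
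\end{equation}
so it suffices to bound $\|b\|_\infty$. Let $\ell=n^\gamma$, with $\gamma>0$ small. Let $\mathcal B_r$ denote a cube of radius $r$, and let $b_\ell$ be the largest root mean square of $b$ over a cube of radius $\ell$.

\emph{Hole filling.} Let $q_0=d+1$. By (G4), the averages of $k^{\pm q_0}$ over $\mathcal B_r$ differ from their means by $\prec r^{-d/2}$. W.o.p., they are therefore bounded by a constant, for all cubes with $\sqrt\ell\le r\le\ell$. Let $z_0$ be the $k$-harmonic function in $\mathcal B_\ell$ with the boundary values of $z$, and let $\mathsf E(r)=\sum_{\mathcal B_r}k|\nabla z_0|^2$. Caccioppoli's inequality gives, for every constant $c$,
\[
\mathsf E(r)\le Cr^{-2}\sum_{\mathcal B_{2r}\setminus\mathcal B_r}k\,(z_0-c)^2 .
\]
On this shell we apply H\"older's inequality, then the Sobolev--Poincar\'e inequality with exponents $2q_0/(q_0-1)$ and $2q_0/(q_0+1)$, and then H\"older's inequality again. The result is $\mathsf E(r)\le C(\mathsf E(2r)-\mathsf E(r))$. Iterating from $\sqrt\ell$ to $\ell$ gives $\mathsf E(\sqrt\ell)\le C\ell^{-2\beta}\mathsf E(\ell)$, where $\beta\in(0,1)$ depends only on $d$ and $C_0$. Together with the energy estimate for $z-z_0$, this yields
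\begin{equation}\label{eq:hole}
\|b\|_\infty\prec\ell^{d/2}\big(\ell^{-\beta}b_\ell+1\big).
\end{equation}

\emph{Local averages.} Let $\bar z$ be the moving average of $z$ over cubes of radius $r=\ell^{1-\beta/d}$, and let $\bar b=\nabla\bar z$. On a cube of radius $2\ell$, the root mean square of $z-\bar z$ is at most $Crb_\ell$, and the oscillation of $\bar z$ is at most $C\ell\|\bar b\|_\infty$. Caccioppoli's inequality for $z$ therefore gives $b_\ell\prec1+\|\bar b\|_\infty+(r/\ell)b_\ell$. The last term can be absorbed.

Each entry of $\bar b$ is the inner product of $b$ with a vector of length $O(r^{-d/2})$. Let $\mathsf b$ be the $L^q$ norm of the random variable $\|b\|_\infty$. By (G4), \eqref{eq:Db} and the hypothesis on $\EE_\xi b$, the $L^q$ norm of $\|\bar b\|_\infty$ is at most $n^{\varepsilon+1/q}(1+r^{-d/2}\mathsf b)$. Inserting this in \eqref{eq:hole}, we obtain
\[
\mathsf b\le n^{2\varepsilon+1/q}\big(\ell^{d/2}+\ell^{-\beta/2}\,\mathsf b\big).
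\]
For small $\varepsilon$ and large $q$, the last term can be absorbed, so that $\mathsf b\le n^{d\gamma}$. Since $\gamma$ is arbitrary, the lemma follows.
\end{proof}

We apply the lemma three times. First take $f=k\mathbf e$. Then $\EE b$ is a translation invariant gradient, so it vanishes. Also $\EE\chi=0$ and $\chi(x)=\langle\nabla\Delta^+\delta_x,\nabla p\rangle$, where $|\nabla\Delta^+\delta_x|^2=O(\log L)$. Using (G4) for $\chi$, we obtain
\begin{equation}\label{eq:p}
\|\nabla p\|_\infty+\|D\nabla p\|+\|\chi\|_\infty\prec1 .
\end{equation}
Next let $\rho$ be white noise on $\Lambda$, independent of $\xi$. Suppose that $f$ is linear in $\rho$ and commutes with joint translations of $(\xi,\rho)$, and that $\|f\|_\infty\prec1$. Then $\EE_\xi b$ is a centred stationary Gaussian field with total variance at most $\EE|b|^2\prec n$. Hence $\|\EE_\xi b\|_\infty\prec1$ holds automatically. We take $f=\nabla\Delta^+\rho$, and then $f=ka_\rho\nabla p$, where
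\[
b_\rho=\Pi\nabla\Delta^+\rho,\qquad a_\rho=\cC(kb_\rho\nabla p).
\]
With \eqref{eq:cov} and \eqref{eq:p}, this gives
\begin{equation}\label{eq:rho}
\|b_\rho\|_\infty+\|a_\rho\|_\infty+\|\Pi(ka_\rho\nabla p)\|_\infty\prec1 .
\end{equation}

Now set $\Gamma=I+\sigma^{-2}S\Delta^+S^T$ and $\rho=\sigma^{-1}S^T\Gamma^{-1/2}g$. By (G1) and \eqref{eq:noise}, the left-hand side of \eqref{eq:rho} is $\prec n^{-\eta}$ for this $\rho$. Since $g\cdot\Gamma^{-1/2}G=\langle\rho,\chi\rangle$, Assumption A3 follows from \eqref{eq:der2} and \eqref{eq:p}.

\subsection{Assumption A2}

Let $\tilde J=\Gamma^{-1/2}J$. By \eqref{eq:der2},
\[
\tilde J=-\mathsf F^T\,\Pi\operatorname{diag}(k\nabla p)\,\cC^{1/2},\qquad \mathsf F=\sigma^{-1}\nabla\Delta^+S^T\Gamma^{-1/2},\qquad \mathsf F^T\mathsf F=I-\Gamma^{-1}.
\]
Hence $\|\tilde J\|\prec1$, which is the upper bound in A2. For the lower bound, we show that $\tilde J\tilde J^T$ concentrates, and then bound its mean from below.

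\begin{lemma}\label{lem:conc}
We have $\|\tilde J\tilde J^T-\EE[\tilde J\tilde J^T]\|\prec n^{-\eta}$.
\end{lemma}

\begin{proof}
By (G4) and (G3), it suffices to bound the two variances of the matrices $B_i=(\partial_i\tilde J)\tilde J^T$. Let $\lambda$ be a unit vector. By the symmetry of second derivatives,
\[
\sum_i|B_i\lambda|^2=\EE_g|D^2(g\cdot\Gamma^{-1/2}G)\tilde J^T\lambda|^2,\qquad
\sum_i|B_i^T\lambda|^2=\EE_g|D\tilde J[\tilde J^Tg]^T\lambda|^2 .
\]
The first expression is $\prec n^{-2\eta}$, uniformly in $\lambda$, by A3. For the second, note that the direction $\tilde J^Tg$ in $\xi$ corresponds to the direction $-a_\rho$ in $u$, with $\rho=\sigma^{-1}S^T\Gamma^{-1/2}g$. By \eqref{eq:der1}, \eqref{eq:p} and \eqref{eq:rho},
\[
\|D\tilde J[\tilde J^Tg]\|\prec\|a_\rho\|_\infty+\|\Pi(ka_\rho\nabla p)\|_\infty\prec n^{-\eta}.\qedhere
\]
\end{proof}

The matrix $\mathcal K=\EE[D\chi\,D\chi^T]$ commutes with translations. Let $\hat{\mathcal K}(\omega)$ be its symbol, for lattice frequencies $\omega\in(-\pi,\pi]^d$.

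\begin{lemma}\label{lem:symbol}
For every $\varepsilon>0$ and large $n$, we have $\hat{\mathcal K}(\omega)\ge n^{-\varepsilon}|\omega|^{-2}$ whenever $0<|\omega|\le n^{-\eta}$.
\end{lemma}

\begin{proof}
Let $\rho(x)=e^{\mathrm i\omega\cdot x}$, and define $X$ and $b=\nabla z$ as in \eqref{eq:der2}, with bilinear pairings. Then $\EE|DX|^2=L^d\hat{\mathcal K}(\omega)$. Let $|b|_x$ be the Euclidean norm of $b$ over the edges that contain $x$, and set
\[
\mathcal I=L^{-d}\sum_x|b|_x\,|\nabla p|_x .
\]
We bound $\mathcal I$ from above by derivatives of $X$, and from below by summation by parts.

\emph{Upper bound.} For distinct edges $e$ and $e'$, equation \eqref{eq:der2} gives
\[
\partial_{u_e}X=-k_eb_e\nabla p_e,\qquad \partial_{u_e}\partial_{u_{e'}}X=k_ek_{e'}\Pi_{ee'}(b_e\nabla p_{e'}+b_{e'}\nabla p_e).
\]
Suppose that $e=\{x,x'\}$ and $e'=\{x,x''\}$. Then $|\Pi_{ee'}|$ is the effective resistance between $x$ and $x'$, multiplied by the probability that the random walk with conductances $k$, started at $x''$, reaches $x'$ before $x$. The resistance is at least $(2d\varkappa)^{-1}$. The probability is at least $(2d\varkappa^2)^{-4}$, because some path of at most four edges joins $x''$ to $x'$ and avoids $x$. Any two vectors satisfy $|a\otimes a'+a'\otimes a|\ge|a||a'|$. Applying this at every node, and using $\cC\succeq C_0^{-1}I$, we obtain
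\[
L^d\mathcal I^2\le\sum_x|b|_x^2|\nabla p|_x^2\le C\varkappa^C\big(|DX|^2+|D^2X|^2\big).
\]
Since $X$ is tame, $\|D^jX\|_{L^2}=O(n^c)$ with $c$ independent of $j$. Splitting the Hermite expansion of $X$ at degree $n^\varepsilon$ therefore gives $\EE|D^2X|^2\le n^\varepsilon\EE|DX|^2+1$. It remains to show that $|\omega|^{-1}\prec\mathcal I$.

\emph{Lower bound.} Let $\zeta_j=e^{\mathrm i\omega_j}-1$, so that $|\zeta|\le|\omega|$. Write $b_j=b(\cdot,j)$ and $\hat f=L^{-d}\sum_x\bar\rho f$. The equation $\nabla^Tk\nabla z=\rho$ gives
\begin{equation}\label{eq:four}
\sum_j\bar\zeta_j\widehat{(kb)_j}=1,\qquad \hat b_j=\zeta_j\hat z,\qquad \hat z\ge\frac1{\varkappa|\zeta|^2},\qquad L^{-d/2}|b|\le\frac{\varkappa}{|\zeta|}.
\end{equation}
Testing the equation with $\bar\rho\chi$ gives $\langle kb,\nabla(\bar\rho\chi)\rangle=\sum_x\chi=0$. By \eqref{eq:p} and \eqref{eq:four}, it follows that
\[
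L^{-d}|\langle kb,\bar\rho\nabla\chi\rangle|\le C|\zeta|\,\|\chi\|_\infty L^{-d/2}|kb|\prec1 .
\]
Since $\mathbf e=\nabla p-\nabla\chi$, we conclude that $|\widehat{(kb)_1}|\prec\mathcal I+1$.

For $j>1$ and an edge field $a$, consider
\[
\mathcal W_j(a)=L^{-d}\sum_x\bar\rho(x)\big(b_j(x)a_1(x+e_j)-b_1(x)a_j(x+e_1)\big).
\]
Then $\mathcal W_j(\mathbf e)=\hat b_j$ and $|\mathcal W_j(\nabla p)|\le2\mathcal I$. In the sum defining $\mathcal W_j(\nabla\chi)$, the coefficient of $\chi(x+e_1+e_j)$ is
\[
\bar\rho(x)\big(b_j(x)-b_1(x)\big)-\bar\rho(x+e_1)b_j(x+e_1)+\bar\rho(x+e_j)b_1(x+e_j).
\]
Because $b$ is a gradient, this equals $\bar\rho(x)(\bar\zeta_jb_1(x+e_j)-\bar\zeta_1b_j(x+e_1))$. As before, it follows that $|\mathcal W_j(\nabla\chi)|\prec1$, and so $|\hat b_j|\prec\mathcal I+1$.

By \eqref{eq:four}, we have $|\zeta_j|\le\varkappa|\zeta|^2|\hat b_j|$ and $|\widehat{(kb)_j}|\le\varkappa^2/|\zeta|$. The first identity in \eqref{eq:four} now gives
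\[
1\le|\zeta|\,\varkappa^3\Big(|\widehat{(kb)_1}|+\sum_{j>1}|\hat b_j|\Big)\prec|\omega|(\mathcal I+1).
\]
Since $|\omega|\le n^{-\eta}$, we obtain $|\omega|^{-1}\prec\mathcal I$.
\end{proof}

For $|\omega|>n^{-\eta}$, we have $|\omega|^{-2}\le\sigma^2$ by \eqref{eq:noise}. Together with Lemma~\ref{lem:symbol}, this gives $\Delta^+\preceq Cn^\varepsilon(\mathcal K+\sigma^2I)$. Since $\EE[JJ^T]=\sigma^{-2}S\mathcal KS^T$ and $SS^T\preceq I$, it follows that $\Gamma\preceq Cn^\varepsilon(I+\EE[JJ^T])$, for every $\varepsilon>0$. Lemma~\ref{lem:conc} now gives the lower bound in A2. This completes the proof of Proposition~\ref{prop:model}.

\subsection{Proof of Proposition \ref{prop:info}}

The first inequality is Jensen's. The middle term is the mutual information between $\xi$ and $y$, which can only decrease if we discard data. We may therefore replace $S$ by the map onto the real Fourier coefficients with $0<|\omega|\le n^{-\eta-\gamma}$, where $\gamma>0$ is small. Then $m\ge cn^{1-d\eta-d\gamma}$ and $\Gamma\succeq n^{2\gamma}I$, and Proposition~\ref{prop:model} still applies.

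Let $\tilde y=\Gamma^{-1/2}y$, $B=\Gamma^{-1/2}DF_0$ and $B'=(BB^T)^{-1}B$. By Gaussian integration by parts, the score of $\tilde y$ is $-\EE[\delta(B')\mid\tilde y]$, where $\delta$ acts on each row. We have $|B'g|\prec\sqrt m$ by A2. By Lemma~\ref{lem:bern}(ii), the trace $\mathcal F$ of the Fisher information of $\tilde y$ is therefore at most $mn^\gamma$. By Stam's inequality \cite{dct}, the entropy of $\tilde y$ is at least $\frac m2\log(2\pi em/\mathcal F)$. Adding $\frac12\log\det\Gamma$ and subtracting the entropy of $w$ shows that the mutual information is at least $\frac12m\gamma\log n$. Taking $d\gamma<\varepsilon$ proves the claim. \qed

\small
\begin{thebibliography}{99}

\bibitem{agt}
{\sc K.~X. Au, M.~M. Graham, and A.~H. Thiery}, {\em Manifold lifting: scaling Markov chain Monte Carlo to the vanishing noise regime}, J. R. Stat. Soc. Ser. B, 85 (2023).

\bibitem{cgq}
{\sc N.~Clozeau, A.~Gloria, and S.~Qi}, {\em Quantitative homogenization for log-normal coefficients}, arXiv:2403.00168 (2024).

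\bibitem{clm}
{\sc T.~Cui, K.~J.~H. Law, and Y.~M. Marzouk}, {\em Dimension-independent likelihood-informed MCMC}, J. Comput. Phys., 304 (2016).

\bibitem{dct}
{\sc A.~Dembo, T.~M. Cover, and J.~A. Thomas}, {\em Information theoretic inequalities}, IEEE Trans. Inform. Theory, 37 (1991).

\bibitem{hntw}
{\sc D.~Huang, J.~Niles-Weed, J.~A. Tropp, and R.~Ward}, {\em Matrix concentration for products}, Found. Comput. Math., 22 (2022).

\bibitem{lt}
{\sc M.~Ledoux and M.~Talagrand}, {\em Probability in Banach Spaces}, Springer, 1991.

\bibitem{lsv}
{\sc Y.~T. Lee, Z.~Song, and S.~S. Vempala}, {\em Algorithmic theory of ODEs and sampling from well-conditioned logconcave densities}, arXiv:1812.06243 (2018).

\bibitem{mcf}
{\sc Y.-A. Ma, T.~Chen, and E.~B. Fox}, {\em A complete recipe for stochastic gradient MCMC}, in Advances in Neural Information Processing Systems 28, 2015.

\bibitem{nw}
{\sc R.~Nickl and S.~Wang}, {\em On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms}, J. Eur. Math. Soc., 26 (2024).

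\bibitem{nps}
{\sc J.~Nolen, G.~A. Pavliotis, and A.~M. Stuart}, {\em Multiscale modelling and inverse problems}, arXiv:1009.2943 (2010).

\bibitem{openai}
{\sc OpenAI}, {\em Subpolynomial query complexity for well-conditioned log-concave sampling}, preprint, \texttt{github.com/openai/math} (2026).

\bibitem{pisier}
{\sc G.~Pisier}, {\em Probabilistic methods in the geometry of Banach spaces}, in Probability and Analysis, Lecture Notes in Math. 1206, Springer, 1986.

\bibitem{sst}
{\sc R.~Scheichl, A.~M. Stuart, and A.~L. Teckentrup}, {\em Quasi-Monte Carlo and multilevel Monte Carlo methods for computing posterior expectations in elliptic inverse problems}, SIAM/ASA J. Uncertain. Quantif., 5 (2017).

\bibitem{ssw}
{\sc C.~Schillings, B.~Sprungk, and P.~Wacker}, {\em On the convergence of the Laplace approximation and noise-level-robustness of Laplace-based Monte Carlo methods for Bayesian inverse problems}, Numer. Math., 145 (2020).

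\bibitem{st}
{\sc D.~A. Spielman and S.-H. Teng}, {\em Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems}, SIAM J. Matrix Anal. Appl., 35 (2014).

\bibitem{tropp}
{\sc J.~A. Tropp}, {\em An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn., 8 (2015).

\bibitem{wang}
{\sc S.~Wang}, {\em Global polynomial-time estimation in statistical nonlinear inverse problems via generalized stability}, arXiv:2601.09007 (2026).

\bibitem{xgp}
{\sc Z.~Xun, S.~Gupta, and E.~Price}, {\em Posterior sampling by combining diffusion models with annealed Langevin dynamics}, arXiv:2510.26324 (2025).

\end{thebibliography}

\end{document}
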